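\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\head}[1]{\bigbreak\begin{center}\textbf{\Large #1}\end{center}}
\newcommand{\st}[1]{\medskip\noindent\textbf{#1}\ \ }

\begin{document}

\title{The Sharp H\"older Exponent in the Calder\'on Problem with Partial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the inverse conductivity problem on a Lipschitz domain in dimension $n\ge3$, with voltages and currents both confined to an open subset of the boundary. We prove that every nonempty open subset determines a $C^{0,1/2}$ conductivity. If the subset is not dense, uniqueness fails in $C^{0,\alpha}$ for every $\alpha<\frac12$.
\end{abstract}
{\bf MR Subject Classification:}\ \ 35R30, 35B60.

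\head{\S 1.\ Introduction}

Electrical impedance tomography seeks to image a body from voltages and currents measured on its surface. Its mathematical study began with Calder\'on \cite{Cal}. In practice only part of the surface can be reached, and the conductivity is not smooth. This paper treats the two restrictions together.

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let $\gamma$ be continuous and positive on $\bar\Omega$. A voltage $f\in H^{1/2}(\partial\Omega)$ induces the potential $u\in H^1(\Omega)$ with
\[
\dv(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f.\tag{1.1}
\]
The Dirichlet-to-Neumann map $\Lambda_\gamma f=\gamma\partial_\nu u$ is defined weakly by
\[
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega).\tag{1.2}
\]
Calder\'on's question is whether $\Lambda_\gamma$ determines $\gamma$.

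Sylvester and Uhlmann \cite{SU} gave a positive answer for smooth $\gamma$, using complex geometrical optics solutions. Haberman and Tataru \cite{HT} reached $C^1$, and Caro and Rogers \cite{CR} reached Lipschitz conductivities. The class $L^\infty\cap W^{1,n}$ was treated by Haberman \cite{Ha} for $n=3,4$, and in higher dimensions in the preprint \cite{CJLT}. Liu \cite{Liu} recently obtained $C^{0,\alpha}$ for $n=3$ and $\alpha>0.8146\ldots$. For merely bounded conductivities a counterexample is given in the preprint \cite{O2}.

We turn to partial data. For a unit vector $e$ and $\epsilon>0$, set
\[
\partial\Omega_{-,\epsilon}=\{x\in\partial\Omega:\ \nu(x)\cdot e<\epsilon\}.
\]
Bukhgeim and Uhlmann \cite{BU} recovered a $C^2$ conductivity from the currents on $\partial\Omega_{-,\epsilon}$, with voltages applied on the whole boundary. Knudsen \cite{Kn} lowered the regularity to $W^{3/2+r,2n}$, $r>0$, and Zhang \cite{Zh} to $C^1\cap H^{3/2}$. Kenig, Sj\"ostrand and Uhlmann \cite{KSU} allowed smaller sets, determined by a point outside the convex hull. Krupchyk and Uhlmann \cite{KU} treated those sets for $C^{1,\delta}\cap H^{3/2}$ and $W^{1,\infty}\cap H^{3/2+\delta}$. All these results need $\frac32$ derivatives, and assume that the conductivities agree on the unobserved boundary. An arbitrary open set of measurements was reached in the preprint \cite{O1}, for $C^\infty$ conductivities on $C^\infty$ domains.

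For a nonempty open set $\Gamma\subset\partial\Omega$, write $\Lambda^\Gamma_\gamma f=(\Lambda_\gamma f)|_\Gamma$, where $f\in H^{1/2}(\partial\Omega)$ has compact support in $\Gamma$. Our results are the following.

\st{Theorem 1.1} Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and open. Let $\gamma_1,\gamma_2\in C^{0,1/2}(\bar\Omega)$ be positive. If $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$, then $\gamma_1=\gamma_2$.

\st{Theorem 1.2} Let $\Omega$ and $\Gamma$ be as above, with $\bar\Gamma\ne\partial\Omega$. There are positive functions $\gamma_1\neq\gamma_2$, belonging to $C^{0,\alpha}(\bar\Omega)$ for every $\alpha<\frac12$, such that $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$.

\medskip
Theorem 1.1 contains the uniqueness theorems for conductivities in \cite{Zh,KU} and the scalar case of \cite{O1}. With $\Gamma=\partial\Omega$ it also enlarges the known H\"older range for full data in every dimension $n\geq3$. Theorem 1.2 rests on a scalar counterexample to unique continuation, which shows that the exponent $\frac12$ in Liu's continuation theorem \cite[Theorem 1.2]{Liu} is sharp. We do not decide what happens for $\alpha<\frac12$ when voltages may be applied on the whole boundary.

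The proof of Theorem 1.1 continues Green functions, as in \cite{LU}. From \cite{O1} we take the overall scheme: a mixed Green function, solving one equation in each variable, is continued towards the diagonal, and its flux transfers solutions of one equation to the other. The estimates in \cite{O1} use many derivatives of the coefficients, and we replace them by three different arguments. First, H\"ormander's $L^2$ method \cite{Ho} extends the mixed Green function up to the diagonal. Second, an identity of Pestov type \cite{PS} in a negatively curved conformal metric shows that its singularity has finite order. Third, the invertibility of the transfer operator forces that order to be zero. We conjugate by a mollified conductivity as in \cite{PPU,Kn,Zh}; mollification at the Carleman scale is also used in \cite{Liu}.

Section 2 contains the approximation results and the local form of the problem. In section 3 we extend the mixed Green function, and in section 4 we bound it by a Carleman estimate. Theorem 1.1 is proved in section 5 and Theorem 1.2 in section 6.

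\head{\S 2.\ Preliminary Results}

Put $L_j=-\dv(\gamma_j\nabla\,\cdot\,)$ and $b_j=\frac12\log\gamma_j$. On functions of $(x,y)\in\R^n\times\R^n$, the operator $L_1$ acts in $x$ and $L_2$ acts in $y$. We write
\[
\Box=\Delta_x-\Delta_y,\qquad\nabla_m=\nabla_x+\nabla_y,\qquad\dv_m=\dv_x+\dv_y .
\]
As in \cite{O1}, a \emph{product solution} is a function $H\in H^1_{loc}$ with $L_1H=L_2H=0$. It solves the conductivity equation in $\R^{2n}$ with coefficient $\gamma_1(x)\gamma_2(y)$, so it is locally $C^{1,1/2}$. Caccioppoli's inequality for difference quotients gives $\nabla_x\nabla_yH\in L^2_{loc}$.

We often use unique continuation: for a positive conductivity in $C^{0,1/2}_{loc}$ on a connected open set, a solution that vanishes on an open subset is zero. This is proved in \cite[Theorem 1.2]{Liu}. After a dilation it also follows in the usual way from Lemma 3.1 below.

Let $U=B(0,\frac12)$ and $K=\bar B(e_n,1)$. Theorem 1.1 will be reduced to the following local statement.

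\st{Proposition 2.1} There is $\delta=\delta(n)\in(0,1)$ with the following property. Suppose that $b_1,b_2$ are bounded on $\R^n$, that $b_j(0)=0$, and that for some $h_0>0$
\[
|b_j(x)-b_j(x')|\le\delta|x-x'|^{1/2}\quad\text{whenever }|x-x'|\le h_0.\tag{2.1}
\]
Let $G_j$ be a symmetric fundamental solution of $L_j$ on $U\times U$ with $|G_j(x,y)|\le C|x-y|^{2-n}$. If $\gamma_1=\gamma_2$ on $U\setminus K$ and $G_1=G_2$ on $(U\setminus K)^2$, then $\gamma_1=\gamma_2$ near $0$.

\medskip
We keep these hypotheses until Proposition 2.1 is proved in section 5. On the set
\[
\mathcal C=\{(x,y)\in U\times U:\ x\ne y,\ \ x\notin K\text{ or }y\notin K\},
\]
define the \emph{mixed Green function} by $H=G_2$ if $x\notin K$, and $H=G_1$ if $y\notin K$. It is a product solution. We also fix
\[
\beta(x)=|x-2e_n|^2-4,\qquad\text{so that}\quad\beta\ge-4|x|\ \text{ on }\R^n,\quad\beta\le-|x|^2\ \text{ on }K.
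\]

Let $\eta_h$ be a nonnegative radial mollifier supported in $B(0,h)$, in $\R^n$ or in $\R^{2n}$. For small $h$ put $\bar b_j=\eta_h*b_j$, $A_j=\nabla\bar b_j$, and
\[
Y_j(x)=\int\eta_h(z)\,z\int_0^1\big(b_j(x-tz)-b_j(x)\big)\,dt\,dz .
\]
Since $\int z\eta_h\,dz=0$, we have $\dv Y_j=b_j-\bar b_j$. Then (2.1) and the product rule give
\[
h^{-1}|Y_j|+|\dv Y_j|+h|A_j|+h^2|\nabla A_j|\le C\delta h^{1/2},\tag{2.2}
\]
\[
-e^{-\bar b_j}L_je^{-\bar b_j}=(\nabla+A_j)\cdot e^{2\dv Y_j}(\nabla-A_j).\tag{2.3}
\]

\st{Lemma 2.2} Let $20h\le\min(h_0,1)$, and let $H$ be a product solution in a region where $|b_j|\le1$. Set
\[
\tilde H=e^{\bar b_1(x)+\bar b_2(y)}H,\qquad V=\eta_h*\tilde H,\qquad V'=\eta_h*V,\qquad|f|_h=|\nabla f|+h^{-1}|f|.
\]
Let $E(P)=h^{-1}\sup_{B(P,10h)}|H|$, and let $\mathcal A(P)$ be the mean of $|\nabla_mV|$ over $B(P,5h)$. Then, with $C=C(n)$,
\[
|\tilde H|_h\le CE,\quad|V-\tilde H|_h+|V'-\tilde H|_h\le C\delta h^{1/2}E,\quad|\nabla_mV'|_h\le Ch^{-1}\mathcal A,\tag{2.4}
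\]
\[
|\Delta_xV|+|\Delta_yV|+|\Delta_xV'|+|\Delta_yV'|\le C\delta h^{-1/2}E.\tag{2.5}
\]
Moreover $\Box V'=\dv_mF+R$, where
\[
|F|\le C\delta h^{1/2}E,\qquad|R|\le C\delta^2E+C\delta h^{-1/2}\mathcal A.\tag{2.6}
\]

\st{Proof} Rescale so that the mollifier has radius $1$, and normalize $\sup_{B(P,10)}|H|=1$. The small parameter in (2.1) and (2.2) becomes $\varepsilon=\delta h^{1/2}$. By Schauder's estimates, $H$ is within $C\varepsilon$, in $C^1(B(P,8))$, of the harmonic function with the same boundary values. Radial mollifiers reproduce harmonic functions. This gives the first two bounds in (2.4), and the third follows from $V'=\eta*V$.

By (2.3),
\[
\Delta_x\tilde H=(\dv A_1)\tilde H-2\dv_x\big((\dv Y_1)\nabla_x\tilde H\big)+O(\varepsilon^2)+\dv_xO(\varepsilon^2).
\]
Convolving this identity and its analogue in $y$ gives (2.5). By (2.4), we may replace $\tilde H$ by $V'$ on the right without changing the form of the errors. Since $A_1$ and $Y_1$ depend only on $x$,
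\begin{align*}
(\dv A_1)V'&=\dv_m(A_1V')-A_1\cdot\nabla_mV',\\
(\dv Y_1)\partial_{x_i}V'&=\dv_m(Y_1\partial_{x_i}V')-Y_1\cdot\nabla_m\partial_{x_i}V'.
\end{align*}
Convolution with $\eta*\eta$ now gives $\Delta_xV'=\dv_mO(\varepsilon)+O(\varepsilon^2+\varepsilon\mathcal A)$. The same holds for $\Delta_yV'$. Undoing the scaling gives (2.6). \hfill$\square$

\medskip
Finally, we recall some geometry. Let $\psi$ be smooth, convex and bounded below on $\R^n$. Put $g=e^{2\psi}|dx|^2$ and $r=e^{-\psi}$. The sectional curvature of a plane $\Pi$ is
\[
\sec(\Pi)=-r^2\big(\operatorname{tr}_\Pi\psi''+|\text{component of }\nabla\psi\text{ normal to }\Pi|^2\big).\tag{2.7}
\]
Thus $(\R^n,g)$ is a Hadamard manifold. Its distance $d(x,y)$ is convex on the product and smooth off the diagonal. By the second variation formula,
\[
\Hess d\,\big((\xi,\xi'),(\xi,\xi')\big)=\int_0^d\big(|\mathcal J'|^2-\sec\cdot|\mathcal J|^2\big).\tag{2.8}
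\]
Here $\mathcal J$ is the normal Jacobi field along the joining geodesic whose end values are the normal parts of $\xi$ and $\xi'$, and $\sec$ refers to the plane spanned by $\mathcal J$ and the geodesic.

\head{\S 3.\ Extension of the Mixed Green Function}

We use the semiclassical calculus for symbols with bounded derivatives, including G\aa rding's inequality for scalar and Hermitian matrix symbols; see \cite[Chapter 4]{Zw}. Weights are modified away from the sets of interest so that their derivatives are bounded. The constants in $O(h)$ and the thresholds for $h$ may depend on the weight.

Call $\phi$ \emph{$c$-convex} if $c\le|\nabla\phi|\le c^{-1}$ and the trace of $\phi''$ is at least $c$ on every $2$-plane containing $\nabla\phi$. Put
\[
P_j=e^{\phi/h}e^{-\bar b_j}h^2L_je^{-\bar b_j}e^{-\phi/h},\qquad Z=-ih\nabla+i\nabla\phi,\qquad J=(1-h^2\Delta)^{1/2}.
\]
Multiplication by $e^{\pm\bar b_j}$ is uniformly bounded on the semiclassical spaces $H^{\pm1}_h$. By (2.2) and (2.3), as operators from $H^1_h$ to $H^{-1}_h$,
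\[
\begin{aligned}
P_j&=(Z-ihA_j)\cdot e^{2\dv Y_j}(Z+ihA_j)\\
&=Z\cdot Z+2Z\cdot(\dv Y_j)Z+h^2\dv A_j+O(h).
\end{aligned}\tag{3.1}
\]

\st{Lemma 3.1} Let $\phi$ be $c$-convex near the closure of a bounded open set $D$. If $\delta\le\delta(n,c)$ and $h$ is small, then
\[
h^{1/2}\|v\|_{H^1_h}\le C\|P_jv\|_{H^{-1}_h}\quad\text{for all }v\in H^1(\R^n)\text{ supported in }\bar D.
\]

\st{Proof} The operator $T=J^{-1}(Z\cdot Z)J^{-1}$ has symbol $\langle\xi\rangle^{-2}\zeta\cdot\zeta$, where $\zeta=\xi+i\nabla\phi$. At its zeros, $h^{-1}[T^*,T]$ has symbol $8\langle\xi\rangle^{-4}\phi''(\zeta,\bar\zeta)$, which is bounded below in terms of $c$. Write $T^*T=TT^*+[T^*,T]$ and apply G\aa rding's inequality. This gives the classical estimate for $Z\cdot Z$, with a constant depending only on $c$. The other terms of (3.1) have norm at most $C(n,c)\delta h^{1/2}+O(h)$, and are absorbed. \hfill$\square$

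\medskip
Let $J_1,J_2$ denote $J$ acting in $x$ and in $y$, and let $\mathcal H^{s,t}$ have the norm $\|J_1^sJ_2^tv\|_{L^2}$. Given bounded open sets $D_1,D_2$, let $\mathcal X^0,\mathcal X^1,\mathcal X^2$ consist of the elements of
\[
\mathcal H^{1,1},\qquad\mathcal H^{-1,1}\oplus\mathcal H^{1,-1},\qquad\mathcal H^{-1,-1}
\]
that are supported in $\bar D_1\times\bar D_2$. Define $\mathcal L:\mathcal X^0\to\mathcal X^1$ and $\mathcal M:\mathcal X^1\to\mathcal X^2$ by
\[
\mathcal Lv=(L_1v,L_2v),\qquad\mathcal M(f_1,f_2)=L_2f_1-L_1f_2 .
\]
Then $\mathcal M\mathcal L=0$, and $\mathcal L$ has closed range because $L_1$ is coercive. For a weight $\phi(x,y)$, define $\mathcal L_h$ and $\mathcal M_h$ in the same way with $P_j$ in place of $L_j$. They differ from $h^2\mathcal L$ and $h^2\mathcal M$ only by multiplications by $e^{\pm\phi/h}$ and $e^{\pm\bar b_j}$.

We call $\phi$ \emph{admissible} on $D_1\times D_2$ if the estimate of Lemma 3.1 holds in each variable, uniformly in the other, and if for small $h$
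\[
\inf_{v\in\mathcal X^0}\|f-\mathcal L_hv\|\le Ch^{-1/2}\|\mathcal M_hf\|,\qquad f\in\mathcal X^1.\tag{3.2}
\]
Such weights give an extension theorem of Hartogs type.

\st{Lemma 3.2} Let $\phi$ be admissible on $D_1\times D_2$, and let $\chi\in C_0^\infty(D_1\times D_2)$ equal $1$ near a compact set $\Sigma$. Let $\mathcal O$ be an open set containing $\operatorname{supp}\chi\cap\{\phi\ge c\}$, and let $H$ be a product solution on $\mathcal O\setminus\Sigma$. For every $c'>c$ there is a product solution on $\mathcal O\cap\{\phi>c'\}$ that equals $H$ outside $\bar D_1\times\bar D_2$.

\st{Proof} Take $c<c_1<c_2<c'$ and a smooth function $\vartheta$, equal to $0$ on $(-\infty,c]$ and to $1$ on $[c_1,\infty)$. Then $f=\vartheta(\phi)\mathcal L((1-\chi)H)$, extended by zero, lies in $\mathcal X^1$, and $\mathcal Mf$ is supported in $\{\phi\le c_1\}$. By (3.2) with $h=1/k$, there are $v_k\in\mathcal X^0$ with
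\[
\|e^{k\phi}(f-\mathcal Lv_k)\|\le Ce^{c_2k}.
\]
Lemma 3.1 in each variable gives $\|e^{k\phi}(v_{k+1}-v_k)\|_{H^1}\le Ck^Ce^{c_2k}$. Hence $v_k$ converges in $H^1_{loc}(\{\phi>c'\})$ to a solution $v$ of $\mathcal Lv=f$. The required function is $(1-\chi)H-v$. \hfill$\square$

\st{Lemma 3.3} If $\phi_j$ is $c$-convex near $\bar D_j$ and $\delta\le\delta(n,c)$, then $\phi_1(x)+\phi_2(y)$ is admissible. Moreover, (3.2) can be realized with $\|v\|\le Ch^{-1/2}\|f\|$.

\st{Proof} Here $P_1$ and $P_2$ act on different factors of a Hilbert tensor product. By Lemma 3.1, $P_j$ has a left inverse $S_j$ of norm $O(h^{-1/2})$ such that $P_jS_j$ is an orthogonal projection. For $v=S_1f_1$ we find
\[
f_1-P_1v=S_2(1-P_1S_1)\mathcal M_hf,\qquad f_2-P_2v=-S_1\mathcal M_hf.
\]
Both assertions follow. \hfill$\square$

\medskip
Near the diagonal our weights are convex only with a small constant $\kappa$, and Lemma 3.3 would lose the endpoint exponent. The next lemma uses the additional convexity available when $\xi+\xi'\ne0$.

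\st{Lemma 3.4} Let $0<\kappa\le1$ and $|e|=1$. Let $\phi_0$ be smooth near $0\in\R^{2n}$, with $\phi_0(0)=0$ and $\nabla\phi_0(0)=(e,-e)$. Suppose that at $0$
\[
\phi_0''(W,\bar W)\ge c\,(\kappa+|\xi+\xi'|^2)|a|^2,\qquad W=(a_1\zeta_1,a_2\zeta_2),\quad a\in\mathbb C^2,\tag{3.3}
\]
whenever $\zeta_1=\xi+i\nabla_x\phi_0$ and $\zeta_2=\xi'+i\nabla_y\phi_0$, with $\xi,\xi'$ real, satisfy $\zeta_1\cdot\zeta_1=\zeta_2\cdot\zeta_2=0$. If $\delta\le\delta(n,c)\kappa^{1/4}$, then on every sufficiently small product of balls $B(0,\varrho)^2$ there is an admissible weight $\phi\ge\phi_0$ that equals $\phi_0$ near $0$.

\st{Proof} \emph{The weight.} Write $w=(x,y)$ and $\phi_s=e\cdot(x-y)+N|w|^2-\varrho^2/8$, with $N$ large and then $\varrho$ small. Let $\Theta$ be smooth and convex, with $\Theta(t)=\max(t,0)$ for $|t|\ge\varrho^2/16$. Put $\phi=\phi_0+\Theta(\phi_s-\phi_0)$. Then $\phi=\phi_0$ near $0$, and $\phi=\phi_s$ for $|w|\ge\varrho/2$. Also
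\[
\nabla\phi=(e,-e)+O(\varrho),\qquad\phi''\ge(1-\Theta')\phi_0''+\Theta'\phi_s''.
\]
Hence $\phi$ satisfies (3.3), with $c/2$ in place of $c$, on $B(0,2\varrho)^2$. The choice $\xi'=\xi$, with $a_1=0$ or $a_2=0$, shows that Lemma 3.1 applies in each variable. Lemma 3.3 applies to $\phi_s$.

\emph{Localization.} To prove (3.2), we may assume that $f$ is orthogonal to the range of $\mathcal L_h$. Put $\mathsf m=\|\mathcal M_hf\|+h\|f\|$. It suffices to show $\|f\|\le Ch^{-1/2}\mathsf m$.

Take a real $\chi\in C_0^\infty(B(0,\varrho)^2)$ with $\chi=1$ for $|w|\le3\varrho/4$. Up to $O(h)$, multiplication by $\chi$ is self-adjoint on each $\mathcal H^{s,t}$, and by (3.1) it commutes with $\mathcal L_h$ and $\mathcal M_h$. Thus for $f'=\chi f$ and for $f'=(1-\chi)f$,
\[
\|\mathcal M_hf'\|\le C\mathsf m,\qquad|(f',\mathcal L_hv)|\le C\mathsf m\|v\|,\quad v\in\mathcal X^0.\tag{3.4}
\]
For $f'=(1-\chi)f$, this also holds with $\phi_s$ in place of $\phi$. Lemma 3.3 splits $f'$ into $\mathcal L_hv$ and a remainder. Pairing with $f'$ gives $\|(1-\chi)f\|\le Ch^{-1/2}\mathsf m$.

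For $f'=\chi f$, (3.4) holds for all $v\in\mathcal H^{1,1}$, with no condition on the support. Put
\[
\mathsf u=(J_1^{-1}J_2\chi f_1,\ J_1J_2^{-1}\chi f_2),\qquad T_j=J_j^{-1}P_jJ_j^{-1},
\]
\[
\mathcal T\mathsf u=(T_2\mathsf u_1-T_1\mathsf u_2,\ T_1^*\mathsf u_1+T_2^*\mathsf u_2).
\]
The rough coefficients in $P_1$ commute with $J_2$, and those in $P_2$ commute with $J_1$. So (3.4) gives $\|\mathcal T\mathsf u\|_{L^2}\le C\mathsf m$. By (3.1), $\mathcal T=\mathcal T^0+\mathcal E+O(h)$, where $\mathcal T^0$ is formed from $Z\cdot Z$ and $\mathcal E$ from the next two terms.

\emph{The main term.} Omitting the superscript $0$ on $T_j^0$, we have
\[
\|\mathcal T^0\mathsf v\|^2=\sum_{j,k}\|T_j^*\mathsf v_k\|^2+([T_2^*,T_2]\mathsf v_1,\mathsf v_1)+([T_1^*,T_1]\mathsf v_2,\mathsf v_2)-2\operatorname{Re}([T_1^*,T_2]\mathsf v_1,\mathsf v_2).
\]
At the common zeros of the symbols of $T_1$ and $T_2$, the commutator terms have principal symbol $8h\phi''(W,\bar W)$, with $a=(-\langle\xi\rangle^{-2}\mathsf v_2,\langle\xi'\rangle^{-2}\mathsf v_1)$. Let $Q$ be the Fourier multiplier with semiclassical symbol
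\[
\big(\kappa+|\mu|^2/(1+|\mu|^2)\big)^{1/4},\qquad\mu=\xi+\xi'.
\]
By (3.3) and G\aa rding's inequality, $\|\mathcal T^0\mathsf v\|\ge c_1h^{1/2}\|Q^2\mathsf v\|$ for $\mathsf v$ supported in $B(0,\varrho)^2$ and small $h$. Here $c_1$ depends only on $c$. Apply this to $\chi'Q^{-1}\mathsf u$, where the cutoff $\chi'$ equals $1$ near $\operatorname{supp}\chi$. Commuting $Q^{-1}$ gives
\[
\|Q^{-1}\mathcal T^0\mathsf u\|\ge c_2h^{1/2}\|Q\mathsf u\|-O(h)\|f\|,\qquad c_2=c_2(c)>0.\tag{3.5}
\]

\emph{The rough terms.} By (2.2), each of $\dv Y_j$ and $h^2\dv A_j$ has the form $q=h\dv_mF$ with $|q|+|F|\le C\delta h^{1/2}$. Split $v$ and $v'$ into the frequencies $|\mu|\le1$ and $|\mu|>1$. Integrate by parts in the term with two low frequencies, and use the bound on $q$ in the other terms. This gives
\[
|(qv,v')|\le C\delta h^{1/2}\big(\|Qv\|\|v'\|+\|v\|\|Qv'\|\big)\le C\delta\kappa^{-1/4}h^{1/2}\|Qv\|\|Qv'\|.
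\]
The factors $J_j^{-1}$ and $ZJ_j^{-1}$ commute with $Q$ up to $O(h)$. Therefore
\[
\|Q^{-1}\mathcal E\mathsf u\|\le C(n)\delta\kappa^{-1/4}h^{1/2}\|Q\mathsf u\|+O(h)\|f\|.
\]
This is absorbed in (3.5). We obtain $\|\chi f\|=\|\mathsf u\|\le Ch^{-1/2}\mathsf m$, as required. \hfill$\square$

\st{Proposition 3.5} If $\delta\le\delta(n)$, there is a ball $U_0$ about $0$ such that the mixed Green function extends to a product solution on $\{(x,y)\in U_0\times U_0:x\ne y\}$.

\st{Proof} Put $\beta_0=\frac1{100}$ and
\[
D=U\cap\{\beta>-\beta_0\},\qquad K_0=K\cap\{\beta\ge-\beta_0\},\qquad S=K\cap\{\beta=-\beta_0\}.
\]
Note that $K_0\subset\bar B(0,\frac1{10})$.

\emph{Step 1: one point near $0$ and the other near $S$.} Let
\begin{align*}
D_1&=B(0,\beta_0/16),&D_1'&=B(0,\beta_0/8),\\
D_2&=B(0,\tfrac13)\cap\{\beta<-\tfrac23\beta_0\},&D_2'&=U\cap\{\beta<-\tfrac12\beta_0\}.
\end{align*}
The sets $D_1'$ and $D_2'$ are disjoint. The function $p(y)=y_1+1-N_1(\beta(y)+\beta_0)^2$ has no critical point in $\bar U$, and it is positive on $S$. Fix $N_1$ so that $p\le-1$ on $U\cap\{|\beta+\beta_0|\ge\beta_0/4\}$. Fix $N_2\ge2$ so that $e^{N_2p}$ is $c$-convex for some $c>0$. Finally, for large $N_3$, put $\phi=N_3\beta(x)+e^{N_2p(y)}$ and
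\[
\mathcal O=(D_1'\times D_2')\cap\{\phi>\tfrac14\}.
\]
The closure $\Sigma$ of $\mathcal O\cap(K\times K)$ is then compact in $D_1\times D_2$. These choices depend only on $n$.

Lemmas 3.2 and 3.3 give a product solution $H^*$ on $\mathcal O\cap\{\phi>\frac12\}$. With $\beta_1=1/(4N_3)$, this set is a neighborhood of $(K\cap\{\beta\ge-\beta_1\})\times S$. If $x\notin K$, moving $x$ in the direction $-e_n$ increases $\phi$, avoids $K$, and leads out of $\bar D_1$. By unique continuation, $H^*=G_2$ for $x\notin K$. The same construction applies with $x$ and $y$ interchanged.

\emph{Step 2: a family of tubes.} Let $f$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $t\ge0$, let $d_t$ be the distance associated with $\psi=\beta+tf(\beta+\beta_1)$. Put
\[
\mathcal O_t=\{(x,y)\in D\times D:\ d_t(x,y)>1\}.
\]
These sets increase with $t$. Two points of $K_0$ are at distance at most $\frac15$ if $t=0$, or if both lie in $\{\beta\le-\beta_1\}$. In particular $\mathcal O_0\subset\mathcal C$.

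We claim that for every $t$ there is a product solution $H_t$ on $\mathcal O_t$ that agrees with $H$ on $\mathcal C\cap\mathcal O_t$. First we check uniqueness. Let $(x,y)\in\mathcal O_t\cap K_0^2$, with, say, $\beta(x)\ge\beta(y)$. Prolong the geodesic from $y$ through $x$. The distance from $2e_n$ is convex along geodesics and is an increasing function of $\beta$. So $\beta$ does not decrease along this ray, and the ray leaves $K$ inside $D$. Thus $H_t(\cdot,y)$ is the continuation of $G_2(\cdot,y)$ along the ray. This proves uniqueness. It also shows that the claim passes to increasing limits in $t$.

\emph{Step 3: crossing the boundary of a tube.} Suppose that $H_t$ exists, and let $(x_0,y_0)$ belong to the compact set $\Xi=\{d_t=1\}\cap K_0^2$. We construct a product solution near this point that agrees with $H_t$ on $\mathcal O_t$ and with $H$ on $\mathcal C$.

If $y_0\in S$, then $\beta(x_0)>-\beta_1$, and we use $H^*$. It agrees with $H_t$ and with $H$ by continuation along the rays of Step 2. The case $x_0\in S$ is symmetric.

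Now let $x_0,y_0\in D$. The geodesic joining them lies in $\{\beta\le0\}$. There $r\le e^4$, $\psi''\ge2\lambda$ and $|\nabla\psi|\le4\lambda$, where $\lambda=1+tf'(\beta+\beta_1)\ge1$. By (2.7), $-\sec\ge4\lambda r^2\ge\max(r^2,|\dot r|)$ along it. Let $r_-$ and $r_+$ be the extreme values of $r$ on this geodesic, and put $\kappa=e^{-8}r_+^2\le1$. Then
\[
\int_0^14\lambda r^2\ge\max(r_-^2,\ r_+-r_-)\ge c\kappa .
\]
Since $|\mathcal J(s)-\mathcal J(s')|^2\le\int_0^1|\mathcal J'|^2$ in a parallel frame, the right side of (2.8) is at least
\[
c\big(|\mathcal J(1)-\mathcal J(0)|^2+\kappa|\mathcal J(0)|^2+\kappa|\mathcal J(1)|^2\big),\tag{3.6}
\]
with an absolute constant $c>0$.

Make separate similarity transformations in $x$ and $y$ so that $x_0=y_0=0$, the metric is Euclidean at both points, and parallel transport between them is the identity. Then $\nabla d_t(0)=(e,-e)$. The constant in (2.1) becomes at most $\delta r_+^{1/2}=e^2\delta\kappa^{1/4}$. Put
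\[
\phi_0=(d_t-1)+(d_t-1)^2-c'\kappa(|x|^2+|y|^2).
\]
For $W$ as in (3.3), the Euclidean and Riemannian Hessians of $d_t$ agree on $(W,\bar W)$. Indeed, the Christoffel terms of a conformal change have trace zero on every $2$-plane containing the gradient. By (3.6), for a small absolute constant $c'$,
\[
\phi_0''(W,\bar W)\ge c\big(|a_1\xi-a_2\xi'|^2+|a_1+a_2|^2+\kappa|a|^2\big).
\]
This implies (3.3), because $|a_j||\xi+\xi'|\le|a_1\xi-a_2\xi'|+|a_1+a_2|$. So Lemma 3.4 applies when $\delta\le\delta(n)$.

Near $0$ we have $\phi_0\le-c'\kappa(|x|^2+|y|^2)$ on $\{d_t\le1\}$. Apply Lemma 3.2 in a slightly larger product of balls, with $\mathcal O=\{\phi_0>-2\varepsilon\}$, $\Sigma=\{d_t\le1,\ \phi_0\ge-2\varepsilon\}$, and $\chi$ supported where $\phi=\phi_0$. For small $\varepsilon$ we obtain a product solution on $\{\phi_0>-\varepsilon\}$, which contains $0$. Moving $x$ in the direction $e$ increases both $d_t$ and $\phi_0$, and leads out of $\bar B(0,\varrho)$. Hence this solution agrees with $H_t$ on $\mathcal O_t$ near $0$.

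It also agrees with $H$ on $\mathcal C$ near this point. Indeed, return to the original coordinates and take small balls $B',B''$ about $x_0,y_0$. Each of $(B'\setminus K)\times B''$ and $B'\times(B''\setminus K)$ is either empty, or is connected and meets $\mathcal O_t$.

Every point of $\Xi$ lies in the closure of $\mathcal O_t$. So, after their domains are shrunk, these local extensions agree on overlaps by unique continuation. For $t'>t$ close to $t$, the set $\mathcal O_{t'}\setminus(\mathcal O_t\cup\mathcal C)$ lies in any prescribed neighborhood of $\Xi$. Thus $H_{t'}$ exists, and the claim holds for all $t$.

Finally, $d_t(x,y)\to\infty$ as $t\to\infty$ for distinct $x,y\in U_0=B(0,\beta_1/8)$. The proposition follows. \hfill$\square$

\head{\S 4.\ Carleman Estimate near the Diagonal}

We now show that the extension, still denoted by $H$, grows at most polynomially. Fix a small $\epsilon>0$, and let $M\ge\epsilon^{-2}$ and $|t|\le\epsilon$. Let $\Psi:\R\to(0,\infty)$ be the inverse of $s\mapsto s/M-1/s$. It is increasing and convex. Define $g$, $r$ and $d=d_t$ from
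\[
\psi=\Psi(\beta+t),\qquad\text{and put}\quad\lambda=\Psi'(\beta+t)=(M^{-1}+\psi^{-2})^{-1},\quad\omega=\omega_t=\lambda r^{-2}.
\]
We work on the sets
\[
\Omega_0=\{|x|<3\sqrt\epsilon,\ \beta>-4\epsilon\},\qquad\Omega_1=\{|x|<\tfrac52\sqrt\epsilon,\ \beta>-3\epsilon\},
\]
\[
\mathcal Z=\{(x,y):\ x\in\Omega_0,\ |x-y|<\sqrt\epsilon\}.
\]
We take $\epsilon$ so small that $\bar{\mathcal Z}\subset U_0^2$ and $|b_j|\le1$ on $B(0,5\sqrt\epsilon)$. In this section $C$ depends only on $n$, while $C_1$ may depend on anything except $M$, $t$ and the parameter $\sigma$ below. Unless otherwise indicated, $r$ and $\lambda$ are evaluated at $x$.

Since $\Psi''(\beta+t)=2\lambda^3/\psi^3$, the following bounds hold near $\Omega_0$:
\[
\begin{gathered}
(7\epsilon)^{-1}\le\psi\le M,\qquad(50\epsilon^2)^{-1}\le\lambda\le\min(M,\psi^2),\\
|\nabla\psi|\le5\lambda,\qquad|\nabla\lambda|\le C\lambda^2/\psi,\qquad2\lambda\le\psi''\le C\lambda^2.
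\end{gathered}\tag{4.1}
\]
So $r$ and $\lambda$ change by bounded factors on $B(x,10/\lambda)$. Since $\lambda\le\log^2r$, decreasing $\epsilon$ makes $\lambda^{10}r^{1/10}$ as small as we wish compared with $\delta$ and $h_0$. We use this without further comment. If $|x-y|\le r^{4/5}$, then $d$ is comparable to $|x-y|/r$.

Part of $H$ is already under control. On $\mathcal Z\cap\{d\ge1\}$,
\[
|H(x,y)|\le e^{C_1M}\qquad\text{if }x\notin K\text{ or }\beta(x)+t\le-\epsilon.\tag{4.2}
\]
In the first case $H=G_2$ and $|x-y|\ge e^{-M}$. In the second, $\psi\le2/\epsilon$ on $B(x,\epsilon/10)$, so $|x-y|$ is bounded below independently of $M$. One of these cases holds whenever $x\in\Omega_0$ is within $10/\lambda$ of the complement of $\Omega_1$.

\st{Lemma 4.1} Let $j\in\{n,n+2\}$, $1\le a\le2$ and $\rho=(d-a)_+$. Let $v$ be real and smooth, with compact support in $\{x\in\Omega_0,\ |x-y|<r^{4/5}\}$. Put
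\[
[v]^2=|\nabla v|^2+\frac{v^2}{r^2\rho^2},\qquad\mathcal R(v)=\int\rho^{j+1}\big(|\Box v|^2+r|\Delta_yv|^2\big)\,dx\,dy,
\]
where all integrals are over $\{d>a\}$. Then
\[
\int\rho^j\lambda[v]^2\,dx\,dy\le C\mathcal R(v),\tag{4.3}
\]
\[
\int\rho^j\frac{|\nabla_mv|^2}{r^2d}\,dx\,dy\le C\mathcal R(v)+C\int\rho^j\lambda^2d\,[v]^2\,dx\,dy.\tag{4.4}
\]

\st{Proof} Up to (4.6), all operators, norms and volumes refer to $g$ in each variable, and $w$ is a real function with the same support condition as $v$. Put $\kappa=\lambda r^2$ and
\[
X=(\nabla_xd,-\nabla_yd),\qquad Y=(\nabla_xw,-\nabla_yw),\qquad\mathsf Dw=\nabla_xw+\mathsf P\nabla_yw,
\]
where $\mathsf P$ is parallel transport from $y$ to $x$. The component of $\mathsf Dw$ along the geodesic is $Xw$.

The operator $\Box_g=\Delta_{g,x}-\Delta_{g,y}$ is the Laplacian of the indefinite metric $g\oplus(-g)$. For that metric $X$ is the gradient of $d$, and $Xd=0$. Multiplying $\Box_gw$ by $\rho^jXw$ and integrating by parts gives
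\[
\begin{aligned}
\int j\rho^{j-1}(Xw)^2+\rho^j\Hess d\,(Y,Y)={}&-\int\rho^j\,\Box_gw\;Xw\\
&+\frac12\int\rho^j(\Box_gd)\big(|\nabla_xw|^2-|\nabla_yw|^2\big).
\end{aligned}\tag{4.5}
\]
By (2.7) and (4.1), $-C\lambda^2r^2\le\sec\le-c\kappa$ along the geodesic, and $\lambda rd$ is small. Hence (2.8) gives
\[
\Hess d\,(Y,Y)\ge c\big(d^{-1}|(\mathsf Dw)^\perp|^2+\kappa|(\nabla_yw)^\perp|^2\big).
\]
The Laplacian comparison theorem gives, in either variable,
\[
0\le\Delta d-(n-1)/d\le C\lambda^2r^2d\le1/d.
\]
Therefore the last term of (4.5) is at most $C\int\rho^j\lambda^2r^2d\,|\mathsf Dw||\nabla w|$.

To recover the radial derivative, fix $x$ and write $\partial$ for differentiation along $\nabla_yd$. Multiplying $\Delta_yw$ by $\rho^{j+1}\partial w$ and using the convexity of $d$, we get
\begin{align*}
\int\big((j+1)\rho^j-\rho^{j+1}\Delta_yd\big)(\partial w)^2\le{}&\int\big((j+1)\rho^j+\rho^{j+1}\Delta_yd\big)|(\nabla_yw)^\perp|^2\\
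&+2\int\rho^{j+1}|\Delta_yw||\partial w|.
\end{align*}
Here $\rho\Delta_yd\le n\le j$. Since $\dv_y(\rho^{j-1}\nabla_yd)\ge(j-1)\rho^{j-2}$, we also have Hardy's inequality $\int\rho^{j-2}w^2\le C\int\rho^j(\partial w)^2$.

Multiply these two inequalities by $\kappa(x)$, integrate in $x$, and combine them with (4.5) and $|\nabla_xw|\le|\mathsf Dw|+|\nabla_yw|$. The last term of (4.5) is absorbed, because $\lambda^2r^2d$ is much smaller than $(\kappa/d)^{1/2}$. The result is
\[
\int\rho^j\Big(\frac{|\mathsf Dw|^2}{d}+\kappa|\nabla w|^2+\kappa\frac{w^2}{\rho^2}\Big)\le C\int\rho^{j+1}\big(|\Box_gw|^2+\kappa d\,|\Delta_yw|^2\big).\tag{4.6}
\]

Now take $w=(r(x)r(y))^{(n-2)/2}v$, and return to Euclidean quantities. The volume element is $(r(x)r(y))^{-n}dx\,dy$, and
\[
\Delta_g(r^{(n-2)/2}v)=r^{(n+2)/2}\big(\Delta v+O(\lambda^2)v\big).
\]
Both $r(y)/r(x)$ and $\mathsf P$ differ from the identity by $O(\lambda rd)$. The right side of (4.6) is therefore at most
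\[
C\int\rho^{j+1}\big(|\Box v|^2+\lambda^2r^2d^2|\Delta_yv|^2+\lambda^4v^2\big)\,dx\,dy.
\]
Since $|v|\le rd\,[v]$, the last two terms on the left dominate $c\int\rho^j\lambda[v]^2$, and they absorb the term $\lambda^4v^2$. As $\lambda^2r^2d^2\le r$, we obtain (4.3). The first term on the left dominates
\[
\int\rho^j\big(c\,r^{-2}d^{-1}|\nabla_mv|^2-C\lambda^2d\,[v]^2\big)\,dx\,dy,
\]
which gives (4.4). \hfill$\square$

\medskip
We apply the lemma twice. Estimate (4.4) shows that $H$ varies slowly along the diagonal. After averaging in that direction, (4.3) can absorb the rough coefficients.

\st{Lemma 4.2} Let $0<\sigma\le\frac15$, $s=(d-1)/\sigma$ and $N=n+23$. Then
\[
\int_{\mathcal Z\cap\{5<s<6\}}\omega H^2\le C\delta^2\int_{\mathcal Z\cap\{s>1\}}s^N\omega H^2+\sigma^{-N}e^{C_1M}.\tag{4.7}
\]

\st{Proof} Cover $\Omega_1$ by balls $B_i=B(x_i,1/\lambda_i)$, where $x_i\in\Omega_1$ and $\lambda_i=\lambda(x_i)$, so that the balls $10B_i\subset\Omega_0$ have bounded overlap. Choose $\theta_i\in C_0^\infty(B_i)$ with $\sum\theta_i=1$ on $\Omega_1$ and $|\nabla^k\theta_i|\le C\lambda_i^k$ for $k\le2$. Put $r_i=r(x_i)$ and
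\[
h_i=c\sigma r_i,\qquad\ell_i=\sigma(r_i/\lambda_i)^{1/2},
\]
\[
R_i^k=\{|x-x_i|<(5-k)/\lambda_i,\ \ |x-y|<(5-k)r_i^{9/10},\ \ s>k\},\qquad1\le k\le4.
\]
A displacement by $20h_i$ changes $s$ by at most $Cc$. A translation $(x,y)\mapsto(x+z,y+z)$ with $|z|\le\ell_i$ changes $\log d$ by at most $C\lambda_i\ell_i$, which is much smaller than $\sigma$. For a small absolute constant $c$, these operations together take $R_i^{k+1}$ into $R_i^k$ and change $s$ by a bounded factor.

Let $\tilde H_i,V_i,V_i',E_i$ be given by Lemma 2.2 with $h=h_i$. The local boundedness estimate for solutions gives
\[
I_i:=\int_{R_i^2}s^NE_i^2\le Ch_i^{-2}\int_{R_i^1}s^NH^2.\tag{4.8}
\]
We shall cut off in $x-y$ at the scale $r_i^{9/10}$. Where such a cutoff is not equal to $1$, we have $s\ge d/2\ge cr_i^{-1/10}$. There its commutators with $\Delta_x$ and $\Delta_y$, applied to a function $f$, are bounded by
\[
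Cr_i^{-9/10}|f|_{h_i}\le\delta s^{10}|f|_{h_i}.\tag{4.9}
\]
Cutoffs in $x$ at the scale $1/\lambda_i$ obey the same bound in that region.

\emph{First application.} Let $\theta$ be a product of cutoffs of these two kinds, adapted to the first two conditions defining $R_i^3$ and $R_i^2$. By (2.5) and (4.9), on $R_i^2$,
\[
|\Delta_x(\theta V_i)|+|\Delta_y(\theta V_i)|\le C(\delta h_i^{-1/2}+\lambda_i+\delta s^{10})E_i .
\]
Apply (4.4) to $\theta V_i$ with $a=1+2\sigma$ and $j=n+2$. Since $d\le2s$ and $\sigma\delta^2/h_i+\lambda_i^2\le C\delta^2/r_i$, we obtain
\[
\int_{R_i^3}s^{n+1}|\nabla_mV_i|^2\le C\delta^2r_iI_i.\tag{4.10}
\]

\emph{Averaging.} Put
\[
v_i(x,y)=\int V_i'(x-z,y-z)\eta_{\ell_i}(z)\,dz,\qquad\|f\|_i^2=\int_{R_i^4}s^{n+1}|f|^2 .
\]
In (2.6), we move $\dv_m$ onto $\eta_{\ell_i}$. Then (2.4)--(2.6) and (4.10) give
\[
\begin{aligned}
\sigma\|\Box v_i\|_i^2&\le C\sigma\big(\delta^2h_i\ell_i^{-2}+\delta^4+\delta^4r_i/h_i\big)I_i\le C\delta^2\lambda_iI_i,\\
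\sigma r_i\|\Delta_yv_i\|_i^2&\le C\delta^2I_i,\\
\big\||v_i-\tilde H_i|_{h_i}\big\|_i^2&\le C\big(\ell_i^2h_i^{-2}\delta^2r_i+\delta^2h_i\big)I_i\le C\delta^2\lambda_i^{-1}I_i.
\end{aligned}\tag{4.11}
\]
On overlapping balls, (2.2) also gives
\[
|\tilde H_i-\tilde H_{i'}|_{h_i}\le C\delta h_i^{1/2}E_i\le C\delta\lambda_i^{-1/2}E_i.\tag{4.12}
\]

\emph{Second application.} Let $\chi_i(x-y)$ equal $1$ for $|x-y|\le r_i^{9/10}/2$ and be supported in $|x-y|<r_i^{9/10}$. Apply (4.3) to $v=\sum\theta_i\chi_iv_i$ with $a=1+4\sigma$ and $j=n$. We claim that
\[
\sigma^{-n}\mathcal R(v)\le C\delta^2\sum_i\lambda_iI_i+\sigma^{-N-2}e^{C_1M}.\tag{4.13}
\]
The terms in which no derivative falls on a cutoff are covered by (4.11). Where one of the relevant $\chi_i$ is not $1$, we use (4.9) and $\int_{R_i^4}s^N|v_i|_{h_i}^2\le CI_i$. For a ball $B_i$ not contained in $\Omega_1$, (4.2) gives $I_i\le\sigma^{-N-2}e^{C_1M}$, and there are at most $e^{C_1M}$ balls. Such balls contribute only to the last term of (4.13).

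In the remaining region $\sum\theta_i=1$. So, for any $i'$ with $x\in B_{i'}$, the commutator terms equal
\[
\sum_i(2\nabla\theta_i\cdot\nabla_x+\Delta\theta_i)(v_i-\tilde H_{i'}).
\]
By (4.11) and (4.12), they contribute at most $C\sum\lambda_i^2\cdot\delta^2\lambda_i^{-1}I_i$. This proves (4.13).

On $\{5<s<6\}$, the left side of (4.3) dominates $c\sigma^{n-2}\int\omega v^2$, and all the relevant $\chi_i$ equal $1$. For $x\in\Omega_1$, (4.11) and (4.12) allow us to replace $v$ by $\tilde H_{i'}$, and hence by $H$, with an error already present in (4.13). For $x\notin\Omega_1$ we use (4.2). Multiplying by $\sigma^2$ and using (4.8) gives (4.7). \hfill$\square$

\st{Proposition 4.3} If $\delta\le\delta(n)$, then $|H(x,y)|\le C_1|x-y|^{-C_1}$ near $(0,0)$.

\st{Proof} The quantity
\[
\mathcal N(t)=\int_{\mathcal Z}\min\big((d_t-1)_+,1\big)^{N+1}\omega_tH^2
\]
is finite by Proposition 3.5. Multiply (4.7) by $\sigma^N$ and integrate over $0<\sigma\le\frac15$. The left side then dominates the part of $\mathcal N(t)$ where $d_t\le2$, up to a constant depending on $n$. The corresponding part on the right has the factor $C\delta^2$, and is absorbed. Hence
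\[
\mathcal N(t)\le C\int_{\mathcal Z\cap\{d_t>2\}}d_t^N\omega_tH^2+e^{C_1M}.
\]
Put $t_i=t-i/(4M)$. Since $\Psi'\le M$, on the set $\{2e^{(i-1)/4}<d_t\le2e^{i/4}\}$ we have $d_{t_i}>\frac32$. If $t_i\ge-\epsilon$, then also $\omega_t\le e^{Ci}\omega_{t_i}$. If $t_i<-\epsilon$, then $d_{-\epsilon}>1$ on this set, and (4.2) with $t=-\epsilon$ bounds $H$ there. Therefore
\[
\mathcal N(t)\le C\sum_{i\ge1,\ t_i\ge-\epsilon}e^{Ci}\mathcal N(t_i)+e^{C_1M}.
\]
Induction over the at most $8\epsilon M$ steps gives $\mathcal N(\epsilon)\le e^{C_1M}$.

For $t=\epsilon$, we have $\psi\ge M\epsilon/2$ on $B(0,\epsilon/8)$. Thus $d_\epsilon(x,y)\ge e^{M\epsilon/2}|x-y|$ on $B(0,\epsilon/32)^2$. So the integral of $H^2$ over the part of this set where $|x-y|\ge2e^{-M\epsilon/2}$ is at most $e^{C_1M}$. Since $M$ is arbitrary, the local boundedness estimate finishes the proof. \hfill$\square$

\head{\S 5.\ The Uniqueness Proof}

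Shrink $U_0$ so that Proposition 4.3 holds on $U_0\times U_0$. For an $L_2$-solution $u$ near $x$ and an $L_1$-solution $v$ near $y$, define
\begin{align*}
Tu(x)&=\int\gamma_2(y)\big(u(y)\nabla_yH(x,y)-H(x,y)\nabla u(y)\big)\cdot\nabla\chi(y)\,dy,\\
T'v(y)&=\int\gamma_1(x)\big(v(x)\nabla_xH(x,y)-H(x,y)\nabla v(x)\big)\cdot\nabla\chi(x)\,dx.
\end{align*}
In each formula $\chi$ is a cutoff with small support, equal to $1$ near the point of evaluation. The vector fields are divergence free away from that point, so the choice of $\chi$ does not matter. The function $Tu$ solves $L_1Tu=0$ wherever $u$ is defined, and similarly $L_2T'v=0$. Outside $K$, Green's formula gives $Tu=u$ and $T'v=v$. By unique continuation in $U_0$ and in $U_0\setminus\{y\}$,
\[
T1=T'1=1,\qquad TG_2(\cdot,y)=H(\cdot,y),\qquad T'H(\cdot,y)=G_2(\cdot,y).\tag{5.1}
\]
Let $m(x,s)$ be the supremum of $|Tu(x)|$ over the $L_2$-solutions with $|u|\le1$ on $B(x,s)$. It is nonincreasing in $s$. Interior estimates and (5.1) give
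\[
\begin{gathered}
m(x,s)\le Cs^{n-2}\sup_{s/4\le|x-y|\le s}|H(x,y)|,\\
|H(x,y)|\le C\,m\big(x,\tfrac12|x-y|\big)\,|x-y|^{2-n}.
\end{gathered}\tag{5.2}
\]

\st{Lemma 5.1} The function $m(x,s)$ is bounded for $x$ near $0$ and small $s$.

\st{Proof} Fix a small $\varrho>0$, and put $q(s)=\sup\{m(x,s):|x|\le2\varrho-\sqrt s\}$. This function is nonincreasing, and $q(s)\le Cs^{-N}$ for some $N$ by Proposition 4.3. Suppose that $q$ is unbounded. By almost maximizing $s^{N+1}q(s)$ on shorter and shorter intervals, we find $s_k\to0$ such that
\[
q_k:=q(s_k)\to\infty,\qquad q(s)\le2(s_k/s)^{N+1}q_k\quad\text{for }s\le s_k.
\]
Choose $|x_k|\le2\varrho-\sqrt{s_k}$ with $m(x_k,s_k)\ge q_k/2$. If $|x-x_k|\le\sqrt{s_k}/4$, then $m(x,s)\le q(\min(s,s_k/2))$. By (5.2), the functions
\[
H_k(x,y)=q_k^{-1}s_k^{n-2}H(x_k+s_kx,\ x_k+s_ky)
\]
are bounded by $C|x-y|^{2-n}(1+|x-y|^{-N-1})$ on sets that exhaust $\R^{2n}$. A subsequence converges in $C^1_{loc}$ off the diagonal to a function $H_\infty$ that is harmonic in each variable. The first inequality of (5.2) shows that $H_\infty\ne0$.

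Let $\Phi$ be the fundamental solution of $-\Delta$. By the bound just obtained,
\[
H_\infty(x,y)=p(y,\partial_x)\Phi(x-y),
\]
where $p(y,\cdot)$ is a harmonic polynomial of bounded degree with coefficients continuous in $y$. Rescale the last identity in (5.1) and divide it by $q_k^2$. Its right side tends to zero. By Green's formula, the limit is
\[
\big(p(y',-\partial)\,p(y,\partial)\Phi\big)(y'-y)=0,\qquad y'\ne y.
\]
Choose $y$ where the degree of $p(y,\cdot)$ is largest, and let $p_0\neq0$ be its top homogeneous part. As $y'\to y$, the most singular term gives $p_0(\partial)^2\Phi=0$ away from $0$. Hence $|\xi|^2$ divides $p_0(\xi)^2$. Since $|\xi|^2$ is irreducible, it divides $p_0$. This is impossible for a nonzero harmonic polynomial. \hfill$\square$

\st{Proof of Proposition 2.1} Let $x$ be near $0$. By Lemma 5.1 and $T1=1$,
\[
|Tu(x)-u(x)|=|T(u-u(x))(x)|\le C\sup_{B(x,s)}|u-u(x)|\longrightarrow0\quad\text{as }s\to0.
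\]
So $Tu=u$ near $0$, and (5.1) gives $H=G_2$ near $(0,0)$. Now $T'1=1$ and the equation for $G_2$ give
\[
\int\gamma_1\nabla_xG_2(x,y)\cdot\nabla\chi\,dx=1=\int\gamma_2\nabla_xG_2(x,y)\cdot\nabla\chi\,dx .
\]
Let $\chi$ be a rescaled cutoff that shrinks to $y$. Since $|\nabla_xG_2|\le C|x-y|^{1-n}$ and $\gamma_1/\gamma_2$ is continuous, we get $\gamma_1(y)=\gamma_2(y)$. \hfill$\square$

\head{The Proof of Theorem 1.1}

\st{Proof} We first recall why $\gamma_1=\gamma_2$ on $\Gamma$; see \cite{Br}. Fix $x_0\in\Gamma$. Let $v_k$ be $L_1$-solutions with $\int_\Omega\gamma_1|\nabla v_k|^2=1$ whose traces are supported in $\Gamma\cap B(x_0,1/k)$. They are bounded in $H^1$, and every weak limit is a solution with zero trace. So $v_k\to0$ in $L^2$, and Caccioppoli's inequality shows that their energy concentrates at $x_0$. By the equality of the data and Dirichlet's principle,
\[
1\le\int_\Omega\gamma_2|\nabla v_k|^2\longrightarrow\gamma_2(x_0)/\gamma_1(x_0).
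\]
By symmetry, $\gamma_1(x_0)=\gamma_2(x_0)$.

Take a ball $B$ about $x_0$ with $\bar B\cap\partial\Omega\subset\Gamma$, and put $\tilde\Omega=\Omega\cup B$. Extend $\gamma_1$ to a positive $C^{0,1/2}$ function, and set $\gamma_2=\gamma_1$ on $B\setminus\Omega$. Both conductivities are then locally $C^{0,1/2}$ in $\tilde\Omega$. Their Dirichlet Green functions $G_j$ on $\tilde\Omega$ are symmetric and satisfy $0\le G_j\le C|x-y|^{2-n}$ \cite{GW}.

Fix a ball $B_0\subset B\setminus\bar\Omega$ and $F\in C_0^\infty(B_0)$. Let $u\in H_0^1(\tilde\Omega)$ solve $L_1u=F$. The trace on $\partial\Omega$ of any element of $H_0^1(\tilde\Omega)$ has compact support in $\Gamma$. Replace $u$ in $\Omega$ by the $L_2$-solution with the same trace. By (1.2) and the equality of the data, the new function solves $L_2u=F$ in $\tilde\Omega$. Hence $G_1=G_2$ on $B_0\times B_0$.

Let $W$ be the component containing $B_0$ of the interior of $\{\gamma_1=\gamma_2\}$ in $\tilde\Omega$. Unique continuation in each variable gives $G_1=G_2$ on $W\times W$. Suppose that $W\ne\tilde\Omega$. Then some ball in $W$ touches $\partial W$ at a point $p\in\tilde\Omega$, and we may take its radius $\varrho$ as small as we wish.

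By a similarity, move this ball to $B(e_n,1)$ and $p$ to $0$. The H\"older constants of $b_j$ on $B(e_n,3)$ become $O(\varrho^{1/2})$. Let $I$ be the inversion in $\partial K$. It takes $U$ into $B(e_n,3)$ and $U\setminus K$ into $B(e_n,1)$. It transforms $\gamma_j$ and $G_j$ into
\[
|x-e_n|^{4-2n}\gamma_j(Ix),\qquad G_j(Ix,Iy).
\]
Normalize by the common value $\gamma_1(p)=\gamma_2(p)$, and extend the conductivities from $\bar U$ to $\R^n$ by nearest point projection. For small $\varrho$, condition (2.1) holds; the smooth factor affects only $h_0$. Proposition 2.1 gives $\gamma_1=\gamma_2$ near $p$, which contradicts $p\in\partial W$. Thus $W=\tilde\Omega$. \hfill$\square$

\head{\S 6.\ Nonuniqueness below the Exponent $\frac12$}

We construct a solution that passes through ever higher frequencies in a finite distance, as in Miller's anisotropic example \cite{Mi}. To keep the conductivity scalar, we correct an approximate solution by solving the underdetermined linearized equation, in the spirit of \cite{Co}.

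Write $x=(x',t)\in\R^2\times\R$. Fix pairwise nonparallel unit vectors $\omega_1,\dots,\omega_6\in\R^2$. Let $\mathcal F$ be the compact family of harmonic functions
\[
e^t\Big(a\sum_{m=1}^3\cos(\omega_m\cdot x'+\theta_m)+(1-a)\sum_{m=4}^6\cos(\omega_m\cdot x'+\theta_m)\Big),\quad0\le a\le1,\ \theta_m\in\R.
\]

\st{Lemma 6.1} Let $v\in\mathcal F$. If $z$ is harmonic in a ball and $\nabla v\cdot\nabla z=0$, then $z$ is constant.

\st{Proof} Write $v=\sum c_\omega e^{\zeta_\omega\cdot x}$, with $\zeta_\omega=(i\omega,1)$ and $c_\omega\ne0$. Here $\omega$ runs over a finite symmetric subset of the unit circle that contains three pairwise nonparallel vectors. Note that $\zeta_\omega\cdot\zeta_{\omega'}=1-\omega\cdot\omega'$.

In the equation $\sum c_\omega e^{\zeta_\omega\cdot x}\zeta_\omega\cdot\nabla z=0$, the term with index $\omega'$ is annihilated by $(\nabla-\zeta_{\omega'})^2$. Applying these operators for all $\omega'\ne\omega$ gives $\Pi_\omega(\nabla)z=0$, where
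\[
\Pi_\omega(\xi)=(\zeta_\omega\cdot\xi)\prod_{\omega'\ne\omega}\big((\zeta_\omega-\zeta_{\omega'})\cdot\xi-\zeta_\omega\cdot\zeta_{\omega'}\big).
\]
Let $\xi\in\mathbb C^3$ be a common zero of $\xi\cdot\xi$ and all the $\Pi_\omega$. Choose $\omega$ to minimize $\operatorname{Re}\zeta_\omega\cdot\xi$. Every factor in the product has negative real part, so $\zeta_\omega\cdot\xi=0$. Orthogonal null vectors in $\mathbb C^3$ are proportional, so $\xi=c\zeta_\omega$. Next,
\[
0=\Pi_{-\omega}(c\zeta_\omega)=2c\prod_{\omega'\ne-\omega}(c-1)(1+\omega\cdot\omega'),
\]
so $c=0$ or $c=1$. The set of common zeros is therefore finite. By the Nullstellensatz, $z$ is an exponential polynomial with exponents in that set:
\[
z=p_0+\sum p_\omega e^{\zeta_\omega\cdot x}.
\]
Insert this into $\nabla v\cdot\nabla z=0$. The exponents $\zeta_\omega$ give $\zeta_\omega\cdot\nabla p_0=0$ for all $\omega$, so $p_0$ is constant. If some $p_\omega\ne0$, let $l$ be the largest of their degrees, and let $p_\omega^l$ be the parts of degree $l$. For $\omega'\ne\pm\omega$, the exponent $\zeta_\omega+\zeta_{\omega'}$ arises only from that pair. It gives $p^l_\omega/c_\omega=-p^l_{\omega'}/c_{\omega'}$. Using three pairwise nonparallel vectors, we find that all $p_\omega^l$ vanish, a contradiction. \hfill$\square$

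\st{Lemma 6.2} For every $\theta>0$ there are $C_\theta$ and a neighborhood of $\mathcal F$ in $C^{1,3/4}(B(0,6))$ with the following property. For $v$ in this neighborhood and a vector field $F\in C^{0,3/4}$ supported in $B(0,1)$, there are $w,f,F'$ supported in $B(0,6)$ such that
\[
\dv(F+\nabla w+f\nabla v)=\dv F',
\]
\[
\|w\|_{C^{1,3/4}}+\|f\|_{C^{0,3/4}}\le C_\theta\|F\|_{C^{0,3/4}},\qquad\|F'\|_{C^{0,3/4}}\le\theta\|F\|_{C^{0,3/4}}.
\]

\st{Proof} Let $\|F\|_{C^{0,3/4}}=1$. Take $\chi\in C_0^\infty(B(0,3))$ equal to $1$ on $B(0,2)$, and put $w_0=-\chi\Delta^{-1}\dv F$. By Schauder's estimate, $w_0$ is bounded in $C^{1,3/4}$. The function $\rho=\dv(F+\nabla w_0)$ belongs to $C_0^\infty(B(0,3))$, has mean zero, and ranges over a precompact subset of $C^1$.

For $v\in\mathcal F$, consider the functions $\Delta w+\dv(f\nabla v)$ with $w,f\in C_0^\infty(B(0,3))$. By Lemma 6.1, the only distributions that annihilate them are the constants. By the Hahn--Banach theorem they are dense among the test functions of mean zero. Also, by integration in one variable at a time, a test function of mean zero on $(-3,3)^3$ is the divergence of a field supported in that cube, with $C^1$ norm controlled by that of the function.

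Now choose a finite net of functions $\rho$, and for each of them an approximating pair $(w,f)$. This proves the assertion for a fixed $v\in\mathcal F$. The same finitely many pairs work for all nearby $v$. The compactness of $\mathcal F$ completes the proof. \hfill$\square$

\st{Proposition 6.3} There are a uniformly positive $\gamma\in\bigcap_{\alpha<1/2}C^{0,\alpha}(\R^3)$ and a nonzero $u\in C^1(\R^3)$ such that $\dv(\gamma\nabla u)=0$ and $u=0$ for $t\le0$. In $\{t>0\}$, the function $\gamma$ is locally $C^{0,3/4}$.

\st{Proof} For a large $\tau_0$ and $t>0$, put
\[
\tau(t)=\tau_0+e^{1/t},\qquad k(t)=\tau^2\log^2\tau,\qquad\Theta(t)=\int_t^1k,\qquad k_j=j^2\log^2j.
\]
Then $|\tau'|=(\tau-\tau_0)\log^2(\tau-\tau_0)\le k/\tau$, and likewise $|\tau^{(i)}|\le C_i(k/\tau)^i$.

Let $U_j(x')$ be $\sum_{m=1}^3\cos(\omega_m\cdot x')$ for odd $j$, and $\sum_{m=4}^6\cos(\omega_m\cdot x')$ for even $j$. Take $0\le\chi\in C_0^\infty(-1,1)$ with $\sum_j\chi(\cdot-j)=1$. Put $\chi_j(t)=\chi(\tau(t)-j)$ and
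\[
u_0=e^{-\Theta}\sum_j\chi_j(t)U_j(k_jx').
\]
Since $\Delta U_j=-U_j$, we have $\Delta u_0=\dv F_0$, where
\[
F_0=-e^{-\Theta}\sum_jk_j^{-2}\big((k^2-k_j^2+k')\chi_j+2k\chi_j'+\chi_j''\big)\nabla\big(U_j(k_jx')\big).
\]
The expression in the large parentheses is $O(k^2/\tau)$, with the corresponding bounds for its derivatives at the scale $1/k$.

For a point $P$ with $t>0$, write $f^P(x)=f(P+x/k(P))$. Using H\"older norms on $B(0,6)$ and weights evaluated at $P$, define
\[
\|f\|=\sup_P\tau\|f^P\|_{C^{0,3/4}},\quad\|w\|=\sup_P\tau e^\Theta\|w^P\|_{C^{1,3/4}},\quad\|F\|=\sup_P\frac{\tau e^\Theta}{k}\|F^P\|_{C^{0,3/4}}.
\]
These weights change by bounded factors on $B(P,20/k)$. With constants independent of $\tau_0$, we have $\|F_0\|\le C$ and
\[
\|f\nabla w\|\le C\tau_0^{-1}\|f\|\|w\|.\tag{6.1}
\]
Moreover, $e^{\Theta(P)}u_0^P$ is within $C/\tau$ of $\mathcal F$ in $C^{1,3/4}(B(0,6))$.

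Take a partition of unity of bounded overlap at the scale $1/k$, and apply Lemma 6.2 to each piece. Choose $\theta$ small and then $\tau_0$ large. For every $F$ we obtain $w',f',F'$ with
\[
\dv(F+\nabla w'+f'\nabla u_0)=\dv F',\qquad\|w'\|+\|f'\|\le C\|F\|,\qquad\|F'\|\le\tfrac14\|F\|.
\]
Start from $f=w=0$. If $\dv((1+f)\nabla(u_0+w))=\dv F_i$, add to $(w,f)$ the corrections $(w',f')$ associated with $F_i$. The new error is
\[
F_{i+1}=F_i'+f\nabla w'+f'\nabla w+f'\nabla w'.
\]
For large $\tau_0$, (6.1) and induction give $\|F_{i+1}\|\le\frac12\|F_i\|$ and $\|f\|+\|w\|\le C$. In the limit, $\gamma=1+f$ and $u=u_0+w$ satisfy the equation for $t>0$. For large $\tau_0$ we have $\gamma\ge\frac12$ and $u\ne0$.

Since $k\ge\tau|\tau'|$, we have $\Theta(t)\ge\frac12(\tau(t)^2-\tau(1)^2)$ for $t<1$. Thus $|u|+|\nabla u|\le Cke^{-\Theta}\to0$ as $t\to0$. Setting $u=0$ and $\gamma=1$ for $t\le0$ gives a $C^1$ solution on $\R^3$. Finally,
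\[
|\gamma(P)-\gamma(P')|\le C\tau^{-1}\min(1,k|P-P'|)^{3/4},
\]
where $\tau$ and $k$ are evaluated at the point with the larger $t$. For $\alpha<\frac12$ we have $\tau^{-1}\le C_\alpha k^{-\alpha}$, so $\gamma\in C^{0,\alpha}$. \hfill$\square$

\head{The Proof of Theorem 1.2}

\st{Proof} The passage from a failure of unique continuation to equal local data follows Daud\'e, Kamran and Nicoleau \cite{DKN}, who treated anisotropic coefficients.

Regard $\gamma$ and $u$ from Proposition 6.3 as functions on $\R^n$, independent of the extra variables. Choose a ball $B$ centered at a point of $\partial\Omega\setminus\bar\Gamma$, such that $\bar B\cap\bar\Gamma=\emptyset$ and some point $q\in\partial B$ lies outside $\bar\Omega$. Let $I$ be a M\"obius map that takes $B$ onto $\{t>0\}$ and $q$ to infinity, and let $|I'|$ be its conformal factor. For a small $\varepsilon>0$, put
\[
\gamma_1=|I'|^{n-2}\gamma\circ I,\qquad w=1+\varepsilon\,u\circ I,\qquad\gamma_2=w^2\gamma_1 .
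\]
Then $w$ is positive and $C^1$ near $\bar\Omega$, it solves $\dv(\gamma_1\nabla w)=0$, and it equals $1$ outside $B$. By unique continuation in $\{t>0\}$, it is not identically $1$ on $\Omega\cap B$. So $\gamma_1\ne\gamma_2$, and both belong to $C^{0,\alpha}(\bar\Omega)$ for every $\alpha<\frac12$.

Let $v\in H^1(\Omega)$ be real, with trace supported in $\Gamma$. Then $wv$ has the same trace, and
\[
\int_\Omega\gamma_1|\nabla(wv)|^2=\int_\Omega\gamma_2|\nabla v|^2+\int_\Omega\gamma_1\nabla w\cdot\nabla(wv^2).
\]
The last integral is zero. Indeed, $\gamma_1\nabla w$ is bounded, divergence free and supported in $\bar B$, while $wv^2\in W^{1,1}(\Omega)$ has zero trace near $\bar B$. Minimizing over all $v$ with trace $f$ gives $\langle\Lambda_{\gamma_1}f,f\rangle=\langle\Lambda_{\gamma_2}f,f\rangle$. By polarization, $\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$. \hfill$\square$

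\end{document}
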